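\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.4cm,top=3cm,right=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\operatorname{Ric}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}

\title{On concavity and uniqueness in the $\sigma_k$-Yamabe problem}
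\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conformal class on a closed $n$-manifold contains many metrics, and one would like to single out a best one. The $\sigma_k$-Yamabe problem proposes to choose an admissible metric whose Schouten tensor has constant $k$-th elementary symmetric function. In this paper we find a necessary and sufficient condition on $n\ge3$ and $k$ for this choice to be unique up to scale in every class other than that of the round sphere: $k=2$ and $n\in\{3,4\}$. Uniqueness for $(n,k)=(4,2)$ is due to Gursky and Streets, and its failure for $k<n/2$ was known. We decide all the remaining cases. In dimension three we work in a variable for which the admissible metrics form a convex set and the total $\sigma_2$-curvature is concave, as McCann and Zhang did for the monopolist's problem. Together with a sharp eigenvalue bound, this shows that a natural iteration converges to the same metric from every starting point. For each $3\le k\le n$, by contrast, we construct two conformal metrics with the same constant $\sigma_k$-curvature and different volumes.
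\end{abstract}

\maketitle

\section{Introduction}

The uniformization of surfaces has several extensions to higher dimensions, each of which asks for a conformal metric with some scalar function of its curvature constant. Viaclovsky \cite{V00} introduced a family of such problems indexed by $1\le k\le n$. The first is Yamabe's, and the others are fully nonlinear. Solutions are known to exist for $k=2$ \cite{CGY,STW}, for locally conformally flat manifolds \cite{GW03a,LL}, and for $k\ge n/2$ \cite{GV,LN,TW}. A solution is a canonical representative of its conformal class, however, only if there is no other. This paper determines when that can be guaranteed.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$, with scalar curvature $R_g$ and Schouten tensor
\[
A_g=\frac1{n-2}\Big(\Ric_g-\frac{R_g}{2(n-1)}\,g\Big).
\]
Write $\sigma_k(g)$ for the $k$-th elementary symmetric function of the eigenvalues of $g^{-1}A_g$. The metric is called \emph{$k$-admissible} if $\sigma_1(g),\dots,\sigma_k(g)$ are positive. Given a $k$-admissible metric $g_0$, the problem is to find a $k$-admissible metric $g$ conformal to it with
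\begin{equation}\label{yamabe}
\sigma_k(g)=1 .
\end{equation}
On the round sphere the solutions are the round metrics of the appropriate radius \cite{V00,LL}, and the M\"obius group permutes them. This class is therefore set aside whenever uniqueness is discussed. Table \ref{notation} collects our notation.

\begin{table}[ht]
\caption{Notation}\label{notation}
\begin{tabular}{ll}
\toprule
Expression & Geometric meaning\\
\midrule
$g_u=e^{-2u}g_0=\varphi^{-2}g_0$ & a metric conformal to $g_0$, with $\varphi=e^u$\\
$A_u$ & Schouten tensor of $g_u$\\
$\sigma_k(A_u)=e^{-2ku}\sigma_k(g_u)$ & its $k$-th symmetric function, computed relative to $g_0$\\
$T_g=\sigma_1(g)\,g-A_g$ & first Newton tensor of $g$\\
$dv_g$, $dv_0$ & volume measures of $g$ and $g_0$\\
$\cU$ & set of smooth $\varphi>0$ for which $\varphi^{-2}g_0$ is $k$-admissible\\
$\cF(\varphi)$ & total $\sigma_2$-curvature of $\varphi^{-2}g_0$, when $n=3$\\
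$J(u)=\vol(g_u)^{1/3}\cF(e^u)$ & its scale invariant version\\
\bottomrule
\end{tabular}
\end{table}

For $k=1$, uniqueness holds in the class of an Einstein metric, by Obata's theorem \cite{O71}, but fails on $S^1\times S^{n-1}$ \cite{Sch}. The periodic solutions responsible for this failure persist for all $k<n/2$ \cite{V99,CHY}.

At the critical value $k=2$, $n=4$, Gursky and Streets \cite{GS} discovered that solutions are unique; see also He \cite{He}. Their proof equips the admissible metrics with a formal Riemannian structure, along whose geodesics the relevant functional is convex.

Once $k\ge n/2$, admissibility forces the Ricci curvature to be positive \cite{GVW}. This excludes $S^1\times S^{n-1}$, and the set of solutions is compact \cite{GV,LN}. It is thus natural to ask whether the theorem of Gursky and Streets extends to this whole range. To our knowledge, the question has not been decided for any pair with $k\ge n/2$ other than $(n,k)=(4,2)$. We decide it for all of them. The answer is yes for $(n,k)=(3,2)$ (Theorem \ref{T:unique}), and no whenever $k\ge3$ (Example \ref{E:new}).

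Our approach to the positive result comes from economics. Extending work of Figalli, Kim and McCann \cite{FKM}, McCann and Zhang \cite{MZ} studied a maximization problem over $G$-convex functions. They interpolate such functions linearly, so that value and gradient move along a straight line at each point. Pointwise convexity along these lines then makes the feasible set convex and the objective concave. We apply this scheme to the conformal factor $\varphi$. In dimension three it exhibits $J$ as a quotient of two concave functionals on a convex cone. Such a quotient could have several critical points, but it increases under an iteration which linearizes the denominator. An eigenvalue estimate (Theorem \ref{T:gap}) shows that every fixed point attracts, and a convex set cannot be divided into two basins of attraction.

Several ingredients have earlier sources. The convexity of $\cU$ and the first variation of $\cF$ go back to Viaclovsky \cite{V00,V02}. The iteration is of the same type as Rubinstein's Ricci iteration \cite{Ru}, and as the inverse iteration of Abedin and Kitagawa \cite{AK}. The eigenvalue estimate uses an inequality of Andrews (see \cite{CLN}), which is also central to \cite{GS}. In dimension three it does not suffice by itself, and we combine it with a Bochner argument of the kind used for the Alexandrov--Fenchel inequality \cite{SvH}. The existence of a solution, which our proof recovers, is not new.

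Section 2 states the hypotheses and the main results quoted from the literature. Section 3 casts the problem as a maximization over a convex set. Section 4 contains the concavity and uniqueness theorems, followed by the examples which complete the classification. These examples are verified in Section 5. Appendix A supplies a second derivative estimate.

\section{Hypotheses}

Manifolds and metrics are smooth. We refer to the following assumptions by name.
\begin{itemize}
\item[(H0)] $(M,g_0)$ is closed and connected, of dimension $n\ge3$, and $1\le k\le n$.
\item[(H1)] $g_0$ is $k$-admissible.
\item[(H2)] $(M,g_0)$ is not conformally diffeomorphic to the round sphere.
\item[(H3)] $n=3$ and $k=2$.
\end{itemize}

Let $\Gamma_k$ be the set of symmetric $n\times n$ matrices with $\sigma_1,\dots,\sigma_k>0$. It is an open convex cone, stable under the addition of non-negative matrices. On it $\sigma_k^{1/k}$ is concave and has positive definite derivative \cite{CNS}. For $k=2$, the quadratic form $2\sigma_2(W)=(\tr W)^2-|W|^2$ has Lorentzian signature, and $\Gamma_2=\{|W|<\tr W\}$. Hence for $W\in\Gamma_2$ and every symmetric $H$,
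\begin{equation}\label{reverseCS}
\big\langle(\tr W)I-W,\,H\big\rangle^2\ \ge\ 4\,\sigma_2(W)\,\sigma_2(H),
\end{equation}
with equality only if $H$ is a multiple of $W$.

Besides standard elliptic theory \cite{GT}, we rely on the next two theorems. The second is needed only for the four-dimensional case of Theorem \ref{T:class}.

\begin{theorem}[Harnack inequality of Trudinger and Wang \cite{TW}]\label{T:TW}
Under {\rm(H0)--(H3)} there is a constant $C$, depending only on $(M,g_0)$, such that $\max u-\min u\le C$ whenever $g_u$ is $2$-admissible.
\end{theorem}

\begin{theorem}[Uniqueness theorem of Gursky and Streets \cite{GS}]\label{T:GS}
Under {\rm(H0)--(H2)} with $n=4$ and $k=2$, equation \eqref{yamabe} has exactly one $2$-admissible solution conformal to $g_0$.
\end{theorem}

\section{The variational program, admissibility, $G$-convexity}

This section identifies the variable in which the constraint is convex, and computes the variations needed later. With derivatives and norms taken in $g_0$,
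\begin{equation}\label{change}
A_u=A_0+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g_0 .
\end{equation}
In terms of $\varphi=e^u$ this reads
\begin{equation}\label{changephi}
\varphi A_u=\nabla^2\varphi-\cA(x,\varphi,\nabla\varphi),
\qquad
\cA(x,z,p):=\frac{|p|^2}{2z}\,g_0-zA_0(x).
\end{equation}

\begin{remark}[Relation to $G$-convexity]
A smooth $G$-convex function in the sense of \cite{MZ} satisfies $D^2\varphi\ge\cA(x,\varphi,D\varphi)$, where $\cA$ expresses $G_{xx}$ in terms of $(x,G,G_x)$. A $G$-segment is a straight line in $(G,G_x)$, and hypothesis (G3) of \cite{MZ} implies that $\cA$ is convex along such lines. On flat space, the tensor $\cA$ in \eqref{changephi} is the one generated by $G(x,y,z)=z|x-y|^2$. Admissibility is the same kind of constraint, with $\Gamma_k$ in place of the cone of non-negative matrices.
\end{remark}

\begin{lemma}[Admissible factors form a convex cone]\label{L:convex}
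Under {\rm(H0)--(H1)}, the set $\cU$ is a non-empty convex cone.
\end{lemma}

\begin{proof}
It contains $1$ and is invariant under positive multiples. Take $\varphi_0,\varphi_1\in\cU$ and $t\in[0,1]$, and set $\varphi_t=(1-t)\varphi_0+t\varphi_1=e^{u_t}$. Since $|p|^2/z$ is jointly convex on $\{z>0\}$, formula \eqref{changephi} gives
\[
\varphi_tA_{u_t}\ \ge\ (1-t)\,\varphi_0A_{u_0}+t\,\varphi_1A_{u_1}.
\]
The right side lies in $\Gamma_k$ at every point, and therefore so does the left.
\end{proof}

Now assume (H3). For any metric $g$ we have
\begin{equation}\label{RicT}
\Ric_g=\sigma_1(g)\,g+A_g=(\tr T_g)\,g-T_g,\qquad T_g=\tfrac12R_g\,g-\Ric_g .
\end{equation}
Thus $T_g$ is divergence free, by the contracted Bianchi identity. If $g$ is $2$-admissible then $|A_g|<\sigma_1(g)$, so both $T_g$ and $\Ric_g$ are positive definite. The operator
\[
L_gf:=\langle T_g,\nabla_g^2f\rangle_g=\dv_g(T_g\nabla_g f)
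\]
is then elliptic and self-adjoint in $L^2(dv_g)$, and its kernel consists of the constants. Define
\[
\cF(\varphi):=\int_M\sigma_2(g_u)\,dv_{g_u}=\int_M\varphi\,\sigma_2(A_u)\,dv_0 .
\]
This functional is homogeneous of degree one in $\varphi$.

\begin{lemma}[First variations]\label{L:var}
Assume {\rm(H0)} and {\rm(H3)}. If $u$ varies with velocity $\dot u=f$, and $g=g_u$, then
\begin{equation}\label{variations}
\frac{d}{dt}\sigma_2(A_u)=e^{-4u}L_gf,\qquad
\frac{d}{dt}\big(\sigma_2(g)\,dv_g\big)=\big(L_gf+\sigma_2(g)f\big)\,dv_g ,
\end{equation}
and
\begin{equation}\label{firstF}
\frac{d}{dt}\cF(\varphi)=\int_Mf\,\sigma_2(g)\,dv_g=\int_M\dot\varphi\,\sigma_2(A_u)\,dv_0 .
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{change}, with $g$ as background metric, shows that the Schouten tensor has velocity $\nabla^2_gf$. The derivative of $\sigma_2$ at $A_g$ is $T_g$, which gives the first identity. The second follows from $\sigma_2(g)\,dv_g=e^u\sigma_2(A_u)\,dv_0$. Integrating it gives \eqref{firstF}.
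\end{proof}

By \eqref{firstF}, the admissible metrics of constant $\sigma_2$-curvature are the critical points of the program
\begin{equation*}
(P)\qquad\text{maximize}\quad J(u)=\frac{\cF(\varphi)}{\big(\int_M\varphi^{-3}\,dv_0\big)^{-1/3}}\quad\text{among }\varphi=e^u\in\cU .
\end{equation*}
Adding a constant to $u$ changes neither $J(u)$ nor $A_u$. We therefore fix $\alpha\in(0,1)$ and set
\[
\cX:=\{u: e^u\in\cU\}/\R ,
\]
with the topology inherited from $C^{2,\alpha}(M)/\R$. By Lemma \ref{L:convex}, the space $\cX$ is path connected.

\section{Concavity and Uniqueness Results}

The denominator in $(P)$ is a power mean with negative exponent, and so is concave. We begin by showing that the numerator is concave too.

\begin{theorem}[Concavity of the total $\sigma_2$-curvature]\label{T:concave}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H3)}. Then $\cF$ is concave on $\cU$. For all $u,w$ with $e^u,e^w\in\cU$,
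\begin{equation}\label{tangent}
\cF(e^u)\le\int_Me^u\,\sigma_2(A_w)\,dv_0 ,
\end{equation}
with equality if and only if $u-w$ is constant.
\end{theorem}

\begin{proof}
Let $\varphi_t=(1-t)e^w+te^u$, $g=\varphi_t^{-2}g_0$ and $f=\dot\varphi_t/\varphi_t$. Then $\dot f=-f^2$, so Lemma \ref{L:var} yields
\begin{equation}\label{secondF}
\frac{d^2}{dt^2}\cF(\varphi_t)=\int_M\big(-f^2\sigma_2(g)+fL_gf+f^2\sigma_2(g)\big)\,dv_g=-\int_MT_g(\nabla_g f,\nabla_g f)\,dv_g .
\end{equation}
By Lemma \ref{L:convex}, $T_g>0$ along the whole segment. Hence \eqref{secondF} is negative unless $f$ is constant, which happens exactly when $u-w$ is constant. By \eqref{firstF}, the tangent line at $t=0$ takes at $t=1$ the value on the right of \eqref{tangent}.
\end{proof}

If the denominator of $(P)$ is replaced by a linear functional $\int\varphi\rho\,dv_0$, the program becomes a concave one. The next proposition solves its Euler--Lagrange equation.

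\begin{proposition}[The program with a linear denominator]\label{P:solve}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H3)}. For each smooth $\rho>0$ there is a unique pair $(w,c)\in\cX\times(0,\infty)$ with
\begin{equation}\label{linearprog}
\sigma_2(A_w)=c\rho .
\end{equation}
It satisfies
\begin{equation}\label{cbounds}
c\min\rho\le\max\sigma_2(A_0),\qquad c\max\rho\ge\min\sigma_2(A_0)>0 .
\end{equation}
Near each $\rho$, the map $\rho\mapsto w$ extends to a $C^1$ map from $C^\alpha(M)$ to $C^{2,\alpha}(M)/\R$.
\end{proposition}

\begin{proof}
1. At a maximum point of $w$ we have $A_w\le A_0$, and at a minimum point $A_w\ge A_0$. This gives \eqref{cbounds}.

2. Suppose $(w_1,c_1)$ and $(w_2,c_2)$ are solutions. Then \eqref{tangent} gives
\[
0<\cF(e^{w_1})\le c_2\int_Me^{w_1}\rho\,dv_0=\frac{c_2}{c_1}\,\cF(e^{w_1}).
\]
By symmetry $c_1=c_2$. Equality therefore holds, and $w_1-w_2$ is constant.

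3. By \eqref{variations}, the derivative of $(w,s)\mapsto\log\sigma_2(A_w)-s$ at a smooth admissible $g=g_w$ is
\[
(f,\dot s)\longmapsto\sigma_2(g)^{-1}L_gf-\dot s .
\]
The range of $L_g$ consists of the functions of mean zero, and $\sigma_2(g)>0$. So this is an isomorphism from $(C^{2,\alpha}/\R)\times\R$ onto $C^\alpha$. The inverse function theorem now solves \eqref{linearprog} for all nearby data, with $C^1$ dependence. For smooth data the solution is smooth, by elliptic regularity.

4. Put $\rho_t=\rho^{\,t}\sigma_2(A_0)^{1-t}$. The set of $t\in[0,1]$ for which \eqref{linearprog} is solvable with datum $\rho_t$ contains $0$, and is open by step 3. Along this family, \eqref{cbounds} bounds $c$ above and away from zero, and Lemma \ref{L:C2} bounds $\nabla w$ and $\nabla^2w$. Thus $A_w$ stays in a compact subset of $\Gamma_2$. The equation $\sigma_2^{1/2}(A_w)=(c\rho_t)^{1/2}$ is then uniformly elliptic and concave. The Evans--Krylov and Schauder estimates bound all derivatives of $w$, so the set is closed as well.
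\end{proof}

\begin{definition}[Improvement map]
For $u\in\cX$, let $\cR u\in\cX$ be the solution $w$ of $\sigma_2(A_w)=c\,e^{-4u}$.
\end{definition}

The map $\cR:\cX\to\cX$ is well defined and continuous by Proposition \ref{P:solve}. Its fixed points are exactly the $u$ for which $\sigma_2(g_u)$ is constant.

\begin{lemma}[Concavity makes the iteration monotone]\label{L:mono}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H3)}. Then $J(\cR u)\ge J(u)$ for all $u\in\cX$, with equality only if $\cR u=u$.
\end{lemma}

\begin{proof}
Normalize $u$ and $w=\cR u$ so that $g_u$ and $g_w$ have unit volume. By \eqref{tangent},
\[
J(u)=\cF(e^u)\le c\int_Me^{-3u}\,dv_0=c,
\]
with equality only if $u=w$. By H\"older's inequality,
\[
1=\int_Me^{-3u}dv_0\le\Big(\int_Me^{w-4u}dv_0\Big)^{3/4}\Big(\int_Me^{-3w}dv_0\Big)^{1/4}.
\]
Hence $J(w)=c\int_Me^{w-4u}\,dv_0\ge c$.
\end{proof}

The behaviour of $\cR$ near a fixed point is governed by the following estimate, whose constant is attained on the round sphere.

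\begin{theorem}[Sharp spectral gap]\label{T:gap}
Let $g$ be a $2$-admissible metric on a closed connected three-manifold, with $\sigma:=\sigma_2(g)$ constant. If $-L_gf=\lambda\sigma f$ and $f$ is not constant, then $\lambda\ge4$. If $\lambda=4$, then $(M,g)$ is a round sphere.
\end{theorem}

\begin{proof}
All quantities in this proof refer to $g$. We have $\lambda>0$ and $\int f=0$. Normalize $\int f^2=1$, so that
\begin{equation}\label{gap0}
\int T(\nabla f,\nabla f)=\lambda\sigma .
\end{equation}

1. Take $g$ as background metric, let $h$ be smooth, and expand $\cF$ along the segment $\varphi=1+th$ directly from \eqref{changephi}. Its second derivative at $t=0$ is $\int\big(2\sigma_2(\nabla^2h)-(\tr T)|\nabla h|^2\big)$, where the last term comes from the convexity of $\cA$. Comparing with \eqref{secondF} and using \eqref{RicT} gives the integrated Bochner formula
\begin{equation}\label{bochner}
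\int\Ric(\nabla h,\nabla h)=2\int\sigma_2(\nabla^2h)=\int\big((\Delta h)^2-|\nabla^2h|^2\big).
\end{equation}
Set $h=f$ and apply \eqref{reverseCS} with $W=A$ and $H=\nabla^2f$. We obtain
\begin{equation}\label{gap1}
\int\Ric(\nabla f,\nabla f)\le\frac1{2\sigma}\int(L_gf)^2=\frac{\lambda^2\sigma}2 .
\end{equation}

2. Next we recall the proof of Andrews' inequality. Solve $\Delta h=f$. Since $|\nabla^2h|^2\ge f^2/3$, formula \eqref{bochner} gives $\int\Ric(\nabla h,\nabla h)\le2/3$. Also $-\int\langle\nabla f,\nabla h\rangle=1$ and $\Ric>0$. The Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{gap2}
\int\Ric^{-1}(\nabla f,\nabla f)\ge\frac32 .
\end{equation}

3. We claim that at every point
\begin{equation}\label{gap3}
\Ric+4T\ \ge\ 16\,\sigma\Ric^{-1},
\end{equation}
and that the difference is positive definite unless $A$ is a multiple of $g$. Let $a_1,a_2,a_3$ be the eigenvalues of $A$, in any order. In the first eigendirection, $T$ has eigenvalue $\tau=a_2+a_3$ and $\Ric$ has eigenvalue $r=2a_1+\tau>0$. From $\sigma=a_1\tau+a_2a_3$ we get $16\sigma=8r\tau-4\tau^2-4(a_2-a_3)^2$. Thus
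\[
r(r+4\tau)-16\sigma=(r-2\tau)^2+4(a_2-a_3)^2 .
\]
The right side is non-negative, and vanishes only if $a_1=a_2=a_3$. This proves the claim.

4. Evaluate \eqref{gap3} on $\nabla f$ and integrate. By \eqref{gap0}, \eqref{gap1} and \eqref{gap2},
\[
\tfrac12\lambda^2+4\lambda\ge24,\qquad\text{that is,}\qquad(\lambda-4)(\lambda+12)\ge0 .
\]
Hence $\lambda\ge4$.

5. Suppose $\lambda=4$. Then equality holds in \eqref{reverseCS} everywhere, so $\nabla^2f$ is a multiple of $A$ at each point. Since $\langle T,A\rangle=2\sigma$, this means $\nabla^2f=-2fA$. Along any geodesic $f$ thus solves a linear second order equation, so $f$ and $\nabla f$ have no common zero. On an open set where $\nabla f=0$, the eigenvalue equation would force $f=0$. Consequently $\{\nabla f\ne0\}$ is dense. On that set $A$ is a multiple of $g$, by step 3. It follows that $A=(\sigma/3)^{1/2}g$ on $M$, and $\nabla^2f=-2(\sigma/3)^{1/2}fg$. By Obata's theorem \cite{O62}, a closed manifold carrying a non-constant solution of this equation is a round sphere.
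\end{proof}

\begin{theorem}[Uniqueness in dimension three]\label{T:unique}
Assume {\rm(H0)--(H3)}. There is exactly one $2$-admissible metric $g_*=g_{u_*}$ conformal to $g_0$ with $\sigma_2(g_*)=1$. For every $u\in\cX$, the iterates $\cR^ju$ converge smoothly to $u_*$ modulo constants. Moreover, every $2$-admissible metric $g$ in the class satisfies
\begin{equation}\label{sobolev}
\vol(g)^{1/3}\int_M\sigma_2(g)\,dv_g\ \le\ \vol(g_*)^{4/3},
\end{equation}
with equality only for the constant multiples of $g_*$.
\end{theorem}

\begin{proof}
1. \emph{Orbits are precompact.} Fix $u\in\cX$, and let $u_j=\cR^ju$ be normalized to unit volume. Theorem \ref{T:TW} gives $|u_j|\le C$, where here and below $C$ is independent of $j$. We have
\[
\sigma_2^{1/2}(A_{u_{j+1}})=\psi_j:=c_j^{1/2}e^{-2u_j},
\]
and \eqref{cbounds} shows that $C^{-1}\le\psi_j\le C$. Put $D_j=1+\max(|\nabla^2u_j|+|\nabla u_j|^2)$. Then $|\Delta\psi_j|+|\nabla\psi_j|^2\le CD_j$, so Lemma \ref{L:C2} gives $D_{j+1}^2\le CD_j$. Hence $D_j\le\max(C,D_0)$ for all $j$.

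The tensors $A_{u_j}$ therefore remain in a compact subset of $\Gamma_2$. The Evans--Krylov theorem bounds $(u_j)$ in $C^{2,\alpha'}$ for some $\alpha'>0$. By Schauder theory, a bound for $u_j$ in $C^{l,\alpha'}$ gives a bound for $u_{j+1}$ in $C^{l+2,\alpha'}$. So the orbit is precompact in $C^\infty$, and its limit points lie in $\cX$.

2. \emph{Limit points are fixed.} Suppose $u_{j_i}\to\bar u$. The sequence $J(u_j)$ is non-decreasing by Lemma \ref{L:mono}, so it converges to $J(\bar u)$. By continuity, $J(\cR\bar u)=\lim J(u_{j_i+1})=J(\bar u)$. The same lemma now gives $\cR\bar u=\bar u$.

3. \emph{Fixed points attract.} Let $\bar u$ be any fixed point, $g=g_{\bar u}$ and $\sigma=\sigma_2(g)$. By Proposition \ref{P:solve}, $\cR$ extends to a $C^1$ map near $\bar u$ in the Banach space $C^{2,\alpha}/\R$. Identify this space with the functions of mean zero for $dv_g$. Differentiating $\log\sigma_2(A_w)=\log c-4u$ by means of \eqref{variations}, we find
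\[
D\cR(\bar u)=4\sigma\,(-L_g)^{-1}.
\]
This operator is compact. Its non-zero spectrum consists of the numbers $4/\lambda$, with $\lambda$ as in Theorem \ref{T:gap}. By that theorem and (H2), its spectral radius is less than one. In a suitable equivalent norm, $\cR$ is therefore a contraction of a small ball about $\bar u$. Every orbit which enters this ball converges to $\bar u$.

4. \emph{There is only one basin.} By steps 1--3, each orbit converges to a fixed point, and does so smoothly. For a fixed point $\bar u$, the set of $u\in\cX$ with $\cR^ju\to\bar u$ is non-empty. It is open by step 3 and the continuity of $\cR$. These sets are disjoint and cover the connected space $\cX$. Hence there is exactly one fixed point $u_*$. The condition $\sigma_2(g_{u_*})=1$ determines its additive constant.

5. Finally, $J(u)\le J(\cR u)\le\lim J(\cR^ju)=J(u_*)$, and the first inequality is strict unless $u=u_*$ in $\cX$. This is \eqref{sobolev}.
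\end{proof}

Admissibility can be dropped from the uniqueness statement.

\begin{corollary}[At most one solution in each class]
On a closed connected three-manifold, every conformal class other than that of the round sphere contains at most one metric with $\sigma_2=1$.
\end{corollary}

\begin{proof}
Let $g_0$ and $g_u$ be two such metrics. Since $\sigma_1^2=2\sigma_2+|A|^2$, their scalar curvatures never vanish. The two signs agree, because both are the sign of the Yamabe constant of the class. If this sign is positive, Theorem \ref{T:unique} applies. If it is negative, then $-A_0$ and $-A_u$ lie in $\Gamma_2$, and the usual maximum principle applies. Indeed, at a maximum point of $u$ we have $-A_u\ge-A_0$, so $e^{-4u}\ge1$ there. Thus $u\le0$. Exchanging the two metrics gives $u=0$.
\end{proof}

We turn to the other values of $(n,k)$. The two examples below are verified in Section 5. The first is known \cite{Sch,V99,CHY}, and is included for completeness.

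\begin{example}[Non-uniqueness for $k<n/2$]\label{E:old}
If $1\le k<n/2$, some conformal class on $S^1\times S^{n-1}$ contains two non-isometric $k$-admissible metrics with $\sigma_k=1$.
\end{example}

The second has a different cause. Near a metric whose Schouten tensor is non-negative of rank two, the equation for $k\ge3$ degenerates, and a quadratic gradient term enters at the same order as the Laplacian. The resulting model equation can be given two explicit solutions.

\begin{example}[Non-uniqueness for every $k\ge3$]\label{E:new}
Let $3\le k\le n$. Take $M=S^2\times S^{n-2}$ if $n\ge4$, and $M=S^3$ if $n=3$. Some conformal class on $M$ satisfying (H2) contains two metrics $g_+$ and $g_-$ with positive definite Schouten tensors such that
\[
\sigma_k(g_+)=\sigma_k(g_-)=1,\qquad\vol(g_+)\ne\vol(g_-).
\]
\end{example}

\begin{theorem}[Necessary and sufficient condition for uniqueness]\label{T:class}
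For $n\ge3$ and $1\le k\le n$, the following are equivalent:
\begin{itemize}
\item[(i)] for every $n$-manifold $(M,g_0)$ satisfying {\rm(H0)--(H2)}, equation \eqref{yamabe} has at most one $k$-admissible solution conformal to $g_0$;
\item[(ii)] for every such $(M,g_0)$, any two such solutions are isometric;
\item[(iii)] $k=2$ and $n\in\{3,4\}$.
\end{itemize}
\end{theorem}

\begin{proof}
Theorems \ref{T:unique} and \ref{T:GS} show that (iii) implies (i), and (i) trivially implies (ii). If (iii) fails, then $k=1$, or $k=2$ and $n\ge5$, or $k\ge3$. Example \ref{E:old} contradicts (ii) in the first two cases, and Example \ref{E:new} does so in the third.
\end{proof}

\section{Proofs}

It remains to verify Examples \ref{E:old} and \ref{E:new}.

\begin{proof}[Proof of Example \ref{E:old}]
On the cylinder $dt^2+g_{S^{n-1}}$, take $u=u(t)$ and put $\omega=\frac12(1-u'^2)$. By \eqref{change}, $A_u$ has the eigenvalue $u''-\omega$ once and the eigenvalue $\omega$ with multiplicity $n-1$. The cylinder is $k$-admissible because $2k<n$. The equation $\sigma_k(g_u)=\sigma_k(g_0)$ becomes
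\[
(1-u'^2)^{k-1}\big(2k\,u''+(n-2k)(1-u'^2)\big)=(n-2k)\,e^{-2ku}.
\]
Its linearization at $u=0$ is $u''+(n-2k)u=0$. A solution with $u'(0)=0$ and $u(0)\neq0$ small therefore has a later critical point. Since the equation is invariant under time reversal, this solution is periodic. On the quotient by its period, both $g_0$ and $g_u$ are admissible solutions, after a common rescaling. They are not isometric, because the eigenvalue $e^{2u}\omega$ of $g_u^{-1}A_u$ takes different values at the maximum and the minimum of $u$.
\end{proof}

\begin{proof}[Proof of Example \ref{E:new}]
1. \emph{Reduction to $S^2$.} Put $m=n-2$, and let $h$ be a metric on $S^2$ with Gauss curvature $K$. If $n\ge4$, let $g_0$ be the product of $h$ with the unit sphere $S^m$. If $n=3$, give the fibres of the Hopf bundle $S^3\to S^2$ length $2\operatorname{area}(h)$. Choose a connection form $\theta$ whose curvature is twice the area form of $h$, and let $g_0=h+\theta^2$.

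The Ricci eigenvalues on horizontal and vertical vectors are $K$ and $m-1$ in the first case. In the second they are $K-2$ and $2$. In both cases the Schouten tensor has horizontal eigenvalue $a$ and vertical eigenvalue $b$, where
\begin{equation}\label{ab}
b=\frac{K_0-K}{m(m+1)},\qquad a=a_0-mb,\qquad
(K_0,a_0)=\begin{cases}\big(\frac{n(n-3)}2,\frac{n-3}2\big),&n\ge4,\\[2pt](5,1),&n=3.\end{cases}
\end{equation}

For a function $u$ on $S^2$, set
\[
P=a\,h+\nabla_h^2u+du\otimes du-\tfrac12|du|_h^2\,h,\qquad\omega=b-\tfrac12|du|_h^2 .
\]
By \eqref{change}, the horizontal block of $A_u$ is $P$, and its vertical block is $\omega$ times the identity. The mixed block vanishes if $n\ge4$. If $n=3$ it is $\nabla_hu$ rotated by a right angle, because the covariant derivative of the unit vertical field acts on horizontal vectors as this rotation. Taking traces and determinants relative to $h$, we obtain
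\begin{equation}\label{reduced}
\sigma_k(g_u)=
\begin{cases}
e^{2ku}\,\omega^{k-2}\Big[\binom m{k-2}\det P+\binom m{k-1}\omega\tr P+\binom mk\omega^2\Big],&n\ge4,\\[6pt]
e^{6u}\big[\omega\det P-P(\nabla_hu,\nabla_hu)\big],&n=3.
\end{cases}
\end{equation}

2. \emph{The limit equation.} From now on $\nabla$, $\Delta$ and $|\cdot|$ refer to the unit round metric $h_*$ on $S^2\subset\R^3$. Let $z$ be the height function. Call a function \emph{invariant} if it depends only on $s=z^2$. For invariant functions $v,\phi$ and small $\delta$, take
\[
h=\frac{e^{2\delta^2\phi}}{K_0-m(m+1)\delta}\,h_*,\qquad u=\delta v .
\]
Then $K=(K_0-m(m+1)\delta)\,e^{-2\delta^2\phi}(1-\delta^2\Delta\phi)$, and \eqref{ab} gives
\begin{align*}
h^{-1}P&=a_0I+\delta\,(K_0\nabla^2v-mI)+O(\delta^2),\\
\omega&=\delta+\delta^2K_0\Big(\frac{(\Delta+2)\phi}{m(m+1)}-\frac12|\nabla v|^2\Big)+O(\delta^3).
\end{align*}
Substituting in \eqref{reduced}, we can write
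\begin{equation}\label{expansion}
\sigma_k(g_u)=\binom m{k-2}a_0^2\,\delta^{k-2}\big(1+\delta\,\cE_\delta(v,\phi)\big).
\end{equation}
By Taylor's formula, $\cE_\delta(v,\phi)$ is a smooth function of $\delta$ and of the $2$-jets of $v$ and $\phi$, including at $\delta=0$. It is invariant when $v$ and $\phi$ are. At $\delta=0$ it equals
\begin{equation}\label{limit}
\cE_0(v,\phi)=\frac{K_0}{a_0}\,N(v)+\gamma\,(\Delta+2)\phi+c_0,\qquad
N(v):=\Delta v-\frac\beta2|\nabla v|^2+\mu v .
\end{equation}
Here $c_0$ is a constant, $\gamma=\frac{(k-2)K_0}{m(m+1)}$, and
\[
(\beta,\mu)=\Big(\frac{(k-2)(n-3)}2,\ \frac{2k}n\Big)\ \text{ if }n\ge4,\qquad
(\beta,\mu)=\Big(3,\ \frac65\Big)\ \text{ if }n=3 .
\]
We shall use only that $\beta>0$, $\gamma>0$ and $0<\mu\le2$. The first two inequalities are where $k\ge3$ enters.

3. \emph{Two solutions of the limit equation.} For functions of $s\in[0,1]$,
\[
\Delta f=4s(1-s)f''+(2-6s)f',\qquad\langle\nabla v,\nabla f\rangle=4s(1-s)\,v'f' .
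\]
Put $\kappa=36/\mu-6>0$ and
\[
f(s)=-\frac2\mu+s+\kappa\Big(\frac{s^2}2-\frac{s^3}3\Big).
\]
Then $f'=1+\kappa s(1-s)\ge1$ on $[0,1]$, while $f(0)=-2/\mu$ and $f(1)=4/\mu$. So the polynomial $\Delta f+\mu f$ vanishes at $s=0$ and at $s=1$. We may therefore define a smooth invariant function $v_0$, up to a constant, by
\[
v_0'=\frac{\Delta f+\mu f}{4\beta\,s(1-s)f'} .
\]
Let $v_\pm=v_0\pm f$. Since $N$ is quadratic,
\[
N(v_+)-N(v_-)=2\big(\Delta f-\beta\langle\nabla v_0,\nabla f\rangle+\mu f\big)=0 .
\]
The kernel of $\Delta+2$ on $S^2$ consists of the linear functions, which are odd. Hence $\Delta+2$ is bijective on smooth invariant functions, and there is a smooth invariant $\phi_0$ with
\[
\cE_0(v_+,\phi_0)=\cE_0(v_-,\phi_0)=0 .
\]
We also record that the mean of $f$ over $S^2$ is not zero:
\begin{equation}\label{meanf}
\int_0^1f(z^2)\,dz=-\frac2\mu+\frac13+\frac{11\kappa}{210}=-\frac\kappa{315}.
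\end{equation}

4. \emph{Both solutions persist.} Let $L_\pm=\Delta-\beta\langle\nabla v_\pm,\nabla\,\cdot\,\rangle+\mu$ be the linearization of $N$ at $v_\pm$. The operator $L_+\oplus L_-$ is Fredholm from pairs of invariant $C^{2,\alpha}$ functions to pairs of invariant $C^\alpha$ functions. Its range is the annihilator of the finite-dimensional space of smooth invariant pairs $(q_+,q_-)$ satisfying
\begin{equation}\label{adjoint}
\Delta q_\pm+\beta\dv(q_\pm\nabla v_\pm)+\mu q_\pm=0 .
\end{equation}

Suppose such a pair also satisfies $\int(q_++q_-)(\Delta+2)\phi=0$ for all smooth invariant $\phi$. Then $q_-=-q_+$, and adding the two equations \eqref{adjoint} gives $\dv(q_+\nabla f)=0$. Integration over polar caps yields $(1-z^2)\,z\,f'(z^2)\,q_+=0$. Thus $q_+=q_-=0$.

Consequently there is a finite-dimensional space $E$ of smooth invariant functions with the following property. The map
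\[
(w_+,w_-,\phi)\longmapsto\big(\cE_0(w_+,\phi),\ \cE_0(w_-,\phi)\big),
\]
defined for invariant $w_\pm\in C^{2,\alpha}$ and $\phi\in\phi_0+E$, has surjective derivative at $(v_+,v_-,\phi_0)$. The kernel of this derivative is finite-dimensional. The implicit function theorem therefore gives, for small $\delta>0$, functions $v_\pm^\delta$ and $\phi^\delta\in\phi_0+E$ such that
\[
\cE_\delta(v_\pm^\delta,\phi^\delta)=0,\qquad(v_\pm^\delta,\phi^\delta)\to(v_\pm,\phi_0)\ \text{ in }C^{2,\alpha}\text{ as }\delta\to0 .
\]

5. \emph{Conclusion.} Let $g_0$ be the smooth metric built from $\delta$ and $\phi^\delta$, and let $g_\pm=e^{-2\delta v_\pm^\delta}g_0$. By \eqref{expansion}, these two metrics have the same constant $\sigma_k>0$. For small $\delta$ we have $P>0$ and $\omega>0$. This makes their Schouten tensors positive definite if $n\ge4$. If $n=3$, the same follows from $P>0$ and $\sigma_3>0$. The equation is thus elliptic at $g_\pm$, so both metrics are smooth. Furthermore, by \eqref{meanf},
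\[
\frac{\vol(g_+)}{\vol(g_-)}=\frac{\int_{S^2}e^{-n\delta v_+^\delta}\,dv_h}{\int_{S^2}e^{-n\delta v_-^\delta}\,dv_h}
=1+\frac{2n\kappa}{315}\,\delta+o(\delta),
\]
which differs from $1$ for small $\delta$. A common rescaling makes $\sigma_k=1$. In the class of the round sphere all admissible solutions are round \cite{V00,LL}, and so have equal volume. Hence our class satisfies (H2).
\end{proof}

\appendix

\section{A second derivative estimate with explicit dependence on the data}

Estimates of the following type are due to Guan and Wang \cite{GW03b}, and we use the test function of Chen \cite{Ch}. We give the proof because step 1 of Theorem \ref{T:unique} needs the square on the left side.

\begin{lemma}[Sublinear bound for second derivatives]\label{L:C2}
Assume {\rm(H0)} and {\rm(H3)}. Let $g_u$ be $2$-admissible, and put $\psi=\sigma_2^{1/2}(A_u)$ and $D=1+\max(|\nabla^2u|+|\nabla u|^2)$. Then
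\[
D^2\le C\big(1+\max|\Delta\psi|+\max|\nabla\psi|^2\big),
\]
where $C$ depends only on $(M,g_0)$, and all derivatives and norms refer to $g_0$.
\end{lemma}

\begin{proof}
1. Put $W=A_u$ and $H=\Delta u+|\nabla u|^2$. Since $W\in\Gamma_2$,
\[
0\le|W|<\tr W=\tr A_0+\Delta u-\tfrac12|\nabla u|^2=\tr A_0+H-\tfrac32|\nabla u|^2 .
\]
Hence $|\nabla u|^2$, $|W|$ and $|\nabla^2u|$ are all at most $C(1+\max(H,0))$. Also $|\nabla u|^2\le2\Delta u+C$, so $H\le C(1+|\nabla^2u|)$. At a maximum point $x_0$ of $H$ it follows that
\begin{equation}\label{A1}
D\le C\big(1+|\nabla^2u(x_0)|\big).
\end{equation}

2. Work in an orthonormal frame, summing over repeated indices. Differentiating \eqref{change} and commuting covariant derivatives gives
\begin{align*}
\Delta W_{ij}&=(\Delta u)_{ij}+2u_{il}u_{jl}+(\Delta u)_iu_j+u_i(\Delta u)_j-\big(|\nabla^2u|^2+u_l(\Delta u)_l\big)\delta_{ij}+O(D),\\
u_l\nabla_lW_{ij}&=u_lu_{lij}+u_lu_{li}u_j+u_iu_lu_{lj}-u_lu_pu_{lp}\,\delta_{ij}+O(D).
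\end{align*}
Adding twice the second line to the first, we get
\[
\Delta W_{ij}+2u_l\nabla_lW_{ij}=H_{ij}+H_iu_j+u_iH_j-\big(|\nabla^2u|^2+u_lH_l\big)\delta_{ij}+O(D).
\]

3. Let $F^{ij}$ be the derivative of $\sigma_2^{1/2}$ at $W$. It is positive definite, and $\tr F=\tr W/\sigma_2^{1/2}(W)\ge1$. We have $F^{ij}\nabla_lW_{ij}=\psi_l$, and by concavity $F^{ij}\Delta W_{ij}\ge\Delta\psi$. At $x_0$, where $\nabla H=0$ and $\nabla^2H\le0$, step 2 therefore yields
\[
\Delta\psi+2\langle\nabla u,\nabla\psi\rangle\le\big(CD-|\nabla^2u|^2\big)\tr F .
\]
Thus $|\nabla^2u(x_0)|^2\le CD+\max|\Delta\psi|+\max|\nabla\psi|^2$. Combining this with \eqref{A1}, and absorbing the term linear in $D$, proves the lemma.
\end{proof}

\end{document}
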